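\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\Z{\mathbf{Z}}
\newcommand\F{\mathbf{F}}
\newcommand\E{\mathbb{E}}
\newcommand\LL{\mathcal{L}}
\newcommand\cS{\mathcal{S}}
\newcommand\Sq{\mathsf{S}}
\newcommand\vol{\operatorname{vol}}
\newcommand\eps{\varepsilon}
\newcommand\wh{\widehat}

\title{An explicit power saving in the Furstenberg--S\'ark\"ozy theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
A subset of $\{1,\dots,X\}$ whose differences include no nonzero square has $O(X^{1-1/1400})$ elements.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $s(X)$ be the maximum size of a subset of $\{1,\dots,X\}$ whose differences include no nonzero square. We prove the following bound.

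\begin{theorem}\label{main}
We have $s(X)\ll X^{1-1/1400}$.
\end{theorem}

\subsection{History}
Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} proved that $s(X)=o(X)$. After improvements by Pintz, Steiger and Szemer\'edi \cite{PSS} and by Bloom and Maynard \cite{BM}, Green and Sawhney \cite{GS} obtained $s(X)\ll Xe^{-c\sqrt{\log X}}$, and highlighted the question of a power saving. Fan and Lott \cite{FL} gained a factor $\sqrt{\log\log X}$ in the exponent, and showed that the van der Corput method cannot give a power saving.

OpenAI \cite{OAI} recently proved that $s(X)\ll X^{1-c}$ for some $c>0$. No numerical value is given there. The exponent has the form $a_0/d$, where $a_0$ is a small constant and $d=(24!)^{161}>10^{3800}$. For cubes the van der Corput method does work, and gives any $c<1/60$ \cite{FLMMR}.

In the other direction, Ruzsa \cite{Ruz} showed that $s(X)\gg X^{0.733}$, and Krachun \cite{Kra} that $s(X)\gg X^{0.7527}$. Thus the existence of a power saving is not new, and Theorem \ref{main} falls well short of determining the true exponent. What is new is the size of the saving, and the method which makes it possible.

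\subsection{Separating the small primes from the large}
The proof in \cite{OAI} uses a seminorm built from reflection positive measures, one for each prime above a threshold $p_0$. Below the threshold it uses the fact that a positive proportion of the choices of residues is favourable. This proportion is exponentially small in the number of primes involved. We use a seminorm of the same kind, on $36$ points and with $p_0=2^{1200}$, but we pay far less for the small primes. There are two steps.

First we prove a Furstenberg--S\'ark\"ozy theorem for measures on $[0,1]\times\prod_{p\le p_0}\Z_p$, with exponent $1/513$ (Proposition \ref{small}). It rests on a rank argument and provides no useful count of square differences.

Second, we show that no count is needed. The seminorm of a set exceeds its density by a factor which we call the energy, and this is $X^{o(1)}$ for well-distributed sets. If there are no square differences, each application of Proposition \ref{small} gives either an efficient density increment or a fixed increase in energy. The danger is that later density increments destroy the energy. We show that an increment at a prime $p$ costs only a bounded factor, which is harmless when $p$ is large enough. Increments at the finitely many remaining primes are carried out in advance. The costs of the large and small primes then simply add, and $864+513<1400$.

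Several ideas come from elsewhere. From \cite{OAI} we take the strategy of correcting a measure with many square differences by a hierarchy of degenerate measures, and of applying the resulting seminorm to signed Fourier lifts. Lemmas \ref{mix} and \ref{decay}, the moment bound \eqref{moment} and Proposition \ref{circle} have counterparts there. Proposition \ref{level} is a version of the arithmetic level $d$ inequality of \cite{GS}, which builds on \cite{KLM}. The rank argument is the one used for the Sperner capacity of the cyclic triangle \cite{Blo,CFGLS}, and the greedy decompositions are density-restoring partitions as in \cite{GPW}.

\subsection{Structure of the paper}
Section \ref{s2} treats the small primes, and Section \ref{s3} constructs the seminorm. Sections \ref{s4} and \ref{s5} connect it with the integers, and Section \ref{s6} establishes its two main properties. Theorem \ref{main} is proved in Section \ref{s7}. Section \ref{s8} comments on the exponent.

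\subsection{Notation}
Throughout,
\[ p_0=2^{1200},\qquad \theta=\tfrac1{864},\qquad \kappa=\tfrac1{1200},\qquad c=\tfrac1{1400},\qquad \delta_0=10^{-4},\qquad R=X^{1/20}. \]
A positive integer is \emph{rough} if it has no prime factor $\le p_0$, and $\omega(q)$ is the number of primes dividing $q$. Functions on $\Z$ are real, and $\wh f(\xi)=\sum_xf(x)e(-\xi x)$. Norms use counting measure on $\Z$ and uniform probability measure on finite groups. Implied constants may depend on $\eps$.

For $x\in\F_p$ with $p$ odd, put $\Sq(x)=2$ if $x$ is a nonzero square and $\Sq(x)=0$ otherwise. Weil's bound for character sums \cite[Chapter 11]{IK} gives, for distinct $a_1,\dots,a_k\in\F_p$ and any signs,
\begin{equation}\label{weil}
\Big|\E_{z\in\F_p}\prod_{i=1}^k\Sq(\pm(z-a_i))-1\Big|\le k2^kp^{-1/2}.
\end{equation}

\section{The small primes}\label{s2}

A \emph{place} is either $\infty$ or a prime $p\le p_0$. Put $b_\infty=2$, $b_2=16$, and $b_p=p^2$ for odd $p$. A \emph{digit} at $v$ is an element of $\Z/b_v\Z$. For digits $a,b$, we write $a\to b$ if $(a,b)=(0,1)$ when $v=\infty$, if $b-a\equiv1\pmod 8$ when $v=2$, and if $b-a$ is a nonzero square modulo $v$ otherwise.

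For a nonempty set $T$ of places, a point of the compact space $Y_T$ consists of an infinite sequence of digits at each $v\in T$. A \emph{cell} of shape $\mathbf j=(j_v)$ is obtained by prescribing the first $j_v$ digits at each $v$. It has volume $\prod b_v^{-j_v}$, and is identified with $Y_T$ by deleting the prescribed digits.

Let $x,y$ be two points, or two cells of the same shape. We call $(x,y)$ \emph{weakly adjacent} if, at every place where they differ, their first differing digits satisfy $a\to b$. We call the pair \emph{adjacent} if in addition they differ at every place.

\begin{proposition}\label{small}
Let $\gamma<1/513$ and $\Lambda\ge1$. There is $M\ge4$ such that, for every probability measure $\nu$ on $Y_T$, either some cell $C$ has $\nu(C)>\Lambda\vol(C)^{1-\gamma}$, or two adjacent cells each have measure at least $1/M$. In both cases the shapes have all entries at most $M$.
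\end{proposition}

\begin{lemma}\label{rank}
A set of cells of a common shape and of volume $u$, no two of which are weakly adjacent, has size at most $u^{-1+1/513}$.
\end{lemma}
\begin{proof}
For each $p\le p_0$ we first find a set $S_p$ of digits, and a complex matrix indexed by $S_p$, of rank at most $b_p^{-1/513}|S_p|$. Its diagonal entries will be nonzero, and any other entry $(a,b)$ will vanish unless $a\to b$.

For $p=2$ take $S_p=\{0,\dots,7\}$ and the identity minus the cyclic shift, which has rank $7$. For odd $p<2^{20}$ take $S_p=\{0,\dots,p-1\}$. The matrix $(\Sq(b-a))$ has a nonzero eigenvalue of multiplicity at least $(p-1)/2$. Subtracting this multiple of the identity leaves rank at most $2p/3$, which suffices.

For $p\ge2^{20}$, let $k$ be maximal with $\log_2p\ge2^{k+2}+2k$. Then $2\le k\le8$, and one checks that $\log_2p\le150k$. Orient an edge from $a$ to $b$ in $(\Z/3\Z)^k$ when $b-a\in\{0,1\}^k\setminus\{0\}$. This graph has no opposite edges and has degree $\Delta=2^{k+1}-2$. We may embed it in $\F_p$, one vertex at a time, so that edges become square differences: by \eqref{weil} there are at least $p2^{-\Delta-1}>3^k$ choices at each step. On the image take the $k$th tensor power of the identity minus the cyclic shift of order $3$. Its rank is $(2/3)^k|S_p|$, and this suffices because $513\log_2(3/2)>300$.

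Now let $\mathcal B$ be the given set of cells. For each finite place $p$ and each digit position, choose an independent random translate of $S_p$. Keep the cells all of whose digits at finite places lie in these translates, and order them lexicographically by their digits at $\infty$, breaking ties arbitrarily. The tensor product of our matrices gives a matrix indexed by the cells kept, which is triangular with nonzero diagonal. Hence at most $\prod_p(b_p^{-1/513}|S_p|)^{j_p}$ cells are kept. The expected number is $|\mathcal B|\prod_p(|S_p|/b_p)^{j_p}$, and the lemma follows.
\end{proof}

It remains to pass from weak adjacency to adjacency without loss in the exponent.

\begin{proof}[Proof of Proposition \ref{small}]
We induct on $n=|T|$. Call a probability measure \emph{$\gamma$-bad} if $\nu(C)\ll\vol(C)^{1-\gamma}$ for all cells and its support contains no adjacent pair. If no $\gamma$-bad measure exists, then the proposition holds for $T$ and $\gamma$. Indeed, cells are clopen, so a weak limit of counterexamples with $M\to\infty$ would be $\gamma$-bad. Repeated application with $\Lambda=1$ then gives the following for large $h$.
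\begin{itemize}
\item[($*$)] If a probability measure $\nu$ charges no two adjacent cells of shape $(h,\dots,h)$, then $\nu(C)\ge\vol(C)^{1-\gamma}$ for some cell with $\vol(C)\asymp e^{-h/2}$.
\end{itemize}
Let $\gamma_*\ge0$ be the infimum of the $\gamma$ for which a $\gamma$-bad measure exists. Suppose for a contradiction that $\gamma_*<\gamma_2<1/513$ for some $\gamma_2$. Let $\eps$ be the reciprocal of a large integer, put $\eta=\eps^{n+1}/2$ and $k=1/\eta$, and let $\nu$ be $(\gamma_*+\eta)$-bad. Let $J\to\infty$ through multiples of $k$, and put $h_s=\eps^{n+1-s}J$ for $0\le s\le n$.

\emph{Step 1.} We construct measures $\nu=\nu_0\ge\dots\ge\nu_k$, of mass at least $J^{-O_\eps(1)}$, and shapes $0=\mathbf j_0\le\dots\le\mathbf j_k$. Cells $C$ of shape $\mathbf j_i$ will have volume $\asymp e^{-i\eta J}$, and will satisfy either $\nu_i(C)=0$ or
\begin{equation}\label{heavy}
\nu_i(C)\ge2^{-i}\vol(C)^{1-\gamma_*+\eta}.
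\end{equation}
In each cell charged by $\nu_i$, apply ($*$) with exponent $\gamma_*-\eta$ and $h=h_0=2\eta J$. Remove the mass of the subcell found, and repeat until half the mass of the cell has gone. Let $\nu_{i+1}$ be the sum of the removed pieces whose shape carries the most mass. There are only $J^{O(1)}$ shapes, so this works. The entries of $\mathbf j_{i+1}-\mathbf j_i$ are at most $h_0$.

\emph{Step 2.} Choose $i<k$, $s<n$, a nonempty $S\subsetneq T$, and a cell $C$ of shape $\mathbf j_i$ charged by $\nu_i$. Identify $C$ with $Y_T$, and choose an adjacent pair $(a,b)$ of cells in $Y_S$ of shape $(h_s,\dots,h_s)$. Let $E$ be the set of $x\in C$ lying over $a$ for which some $y\in C\cap\operatorname{supp}\nu$ lying over $b$ shares its first $h_{s+1}$ digits with $x$ at each place outside $S$. Call a point \emph{exceptional} if it lies in some such $E$.

The projection of $\nu|_E$ to $Y_{T\setminus S}$ charges no two adjacent cells of shape $(h_{s+1},\dots,h_{s+1})$, since these would give an adjacent pair in $\operatorname{supp}\nu$. By induction we may apply ($*$) to it with exponent $\gamma_2$. So $\nu(E)u^{1-\gamma_2}\ll(u\vol C)^{1-\gamma_*-\eta}$ for some $u\asymp e^{-h_{s+1}/2}$. By \eqref{heavy},
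\[ \nu(E)\ll\nu(C)\exp\big(2\eta J-\tfrac12(\gamma_2-\gamma_*-\eta)h_{s+1}\big). \]
There are $e^{O_T(\eps h_{s+1})}$ choices of $(a,b)$. If $\eps$ is small, the exceptional points therefore have measure exponentially small in $J$.

\emph{Step 3.} The other points of $\operatorname{supp}\nu_k$ meet at least $J^{-O_\eps(1)}e^{(1-\gamma_*-\eta)J}$ cells of shape $\mathbf j_k$. Pick one point in each. Their cells of shape $\mathbf j_k+(h_n,\dots,h_n)$ have volume $e^{-J-O_T(\eps J)}$. By Lemma \ref{rank}, the cells of two of these points $x,y$ are weakly adjacent.

Let $i<k$ be maximal such that $x,y$ lie in a common cell of shape $\mathbf j_i$. Within that cell, let $d_v\le\infty$ be the position of their first difference at $v$. Some $d_v$ is at most $h_0$, so one of the $n$ intervals $(h_s,h_{s+1}]$ contains no $d_v$. Put $S=\{v:d_v\le h_s\}$. If $S=T$ then $(x,y)$ is adjacent, and otherwise $x$ is exceptional. Both are impossible.
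\end{proof}

\section{A reflection positive measure}\label{s3}

In this section $p>p_0$.

\subsection{Mixing}
Let $\Gamma$ be a directed graph without loops or opposite edges, with at most $36$ vertices and total degree at most $14$. For a labelling $y$ of its vertices by $\F_p$, let $D_\Gamma(y)$ be the product of $\Sq(y_v-y_u)$ over the edges $u\to v$, and of $1_{y_u\ne y_v}$ over the remaining pairs.

\begin{lemma}\label{mix}
Partition the vertices as $V_0\cup V_1\cup V_2$. Let $D_0$ be the product of the factors of $D_\Gamma$ within $V_0$. For $i=1,2$, let $D_i$ be the product of the other factors within $V_0\cup V_i$, and let $F_i$ be a real function of the labels in $V_0\cup V_i$. Then
\[ |\E F_1F_2(D_\Gamma-D_0D_1D_2)|\le2^{25}p^{-1/2}(\E F_1^2D_0D_1)^{1/2}(\E F_2^2D_0D_2)^{1/2}. \]
\end{lemma}
\begin{proof}
Insert the factors $1_{y_u\ne y_v}$ with $u\in V_1$, $v\in V_2$ one at a time. Then change those corresponding to edges into $\Sq$, again one at a time. There are at most $324+252$ steps, and each alters one factor by a kernel of operator norm at most $p^{-1/2}$. Write the other factors as $PP_uP_v$, where $P_u,P_v\le2^{14}$ collect those involving $u,v$ respectively. The step changes the average by at most
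\[ 2^{14}p^{-1/2}(\E F_1^2PP_u)^{1/2}(\E F_2^2PP_v)^{1/2}. \]
In the first bracket, average out the labels in $V_2$ one at a time. By our choice of order, the neighbours of the label being averaged are always forced to be distinct. So \eqref{weil} bounds the bracket by $2\E F_1^2D_0D_1$. The second bracket is similar.
\end{proof}

\subsection{The construction}
Let $H=\Z/6\Z$. The reflections $i\mapsto1-i$, $3-i$, $5-i$ exchange the \emph{halves} $\{1,2,3\}$, $\{2,3,4\}$, $\{3,4,5\}$ respectively with their complements. Put $i^+=i+2$ for odd $i$, and $i^+=i-2$ for even $i$. This operation commutes with the reflections.

There are five non-crossing pairings of $H$. Three of them, the \emph{folds}, consist of the orbits of a reflection. Fix a reflection. Each of the four pairings other than its own fold has one pair of consecutive points in each half, called a \emph{cap}, and one pair meeting both halves. All four choices of cap positions occur. Give the pairs independent identically distributed labels, and multiply the values of a real function $F$ on a half and on its mirror image. The expectation, summed over the five pairings, is
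\begin{equation}\label{TL}
\E F(a,b,b')^2+\E_b\big(\E_aF(a,a,b)+\E_aF(b,a,a)\big)^2\ge\E F(a,b,b')^2.
\end{equation}

A \emph{pattern} is a map $\phi:H\to S_\phi$, together with a relation $\rightsquigarrow$ on $S_\phi$, of one of three types.
\begin{itemize}
\item Type 0: the identity, with $i\rightsquigarrow j$ when $j\in\{i,i\pm1,i^+\}$.
\item Type 1: the quotient by a non-crossing pairing. For a fold, identify $S_\phi$ with a half of its reflection and use the type 0 relation. For the other two pairings, relate all ordered pairs.
\item Type 2: a non-crossing pairing followed by a map from its pairs to $S_\phi=\{1,2\}$, with all ordered pairs related. We count these as $40$ patterns.
\end{itemize}
In the half $\{1,2,3\}$ the only unrelated ordered pair is $(3,1)$. Hence $\phi(i)\rightsquigarrow\phi(i^+)$ for every pattern and every $i$.

Let $V=H\times H$. Given patterns $\phi,\psi$, form a graph $\Gamma$ on $S_\phi\times S_\psi$ as follows. If $\psi$ has type 0, join $(a,j)$ to $(a',j^+)$ whenever $a\rightsquigarrow a'$. If $\phi$ has type 0, join $(i,b)$ to $(i^+,b')$ whenever $b\rightsquigarrow b'$. Degrees are at most $14$, and there are no opposite edges because $i^+\rightsquigarrow i$ fails in type 0. Give the labels $y\in\F_p^{S_\phi\times S_\psi}$ the density $D_\Gamma$ if either pattern has type 0, and the density $1$ otherwise. Push this measure to $\F_p^V$ by setting $z_{ij}=y_{\phi(i),\psi(j)}$.

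Let $\nu_{st}$ be the sum of these measures over $\phi$ of type $s$ and $\psi$ of type $t$. Define
\[ W_p=m_p^{-1}\sum_{s,t=0}^2\lambda^{s+t}\nu_{st},\qquad\lambda=2^{43}p^{-1/2}, \]
where $m_p$ makes $W_p$ a probability measure. By \eqref{weil}, $m_p\ge\frac12$. Define $W_p'$ by multiplying the terms with $s,t\ge1$ by $\Sq(z_{33}-z_{11})$. Then $z_{33}-z_{11}$ is a nonzero square throughout the support of $W'_p$. All these measures are invariant under the maps $z\mapsto a^2z+b$ with $a\ne0$. The terms other than $\nu_{00}$ have total mass $O(p^{-1/2})$.

Six reflections act on $V$, three in each coordinate. A measure is \emph{reflection positive} if, for each of these reflections $r$, it is invariant under $r$ and $\langle F,F\rangle:=\int F\cdot(F\circ r)\ge0$ for every real $F$ depending on one half of $V$.

\begin{lemma}
The measure $W_p$ is reflection positive.
\end{lemma}
\begin{proof}
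Invariance is clear. By symmetry consider a reflection in the first coordinate, with half $I\times H$. Write $Q_{st}$ for $\langle F,F\rangle$ with respect to $\nu_{st}$. Let $F_\psi$ denote $F$ as a function of labels on $I\times S_\psi$.

Let $t\ge1$, and let $\psi$ range over type $t$. By \eqref{TL}, $Q_{1t}\ge\sum_\psi\E F_\psi^2$. In $\nu_{0t}$ there are at most $9$ edges within $I\times S_\psi$, so Lemma \ref{mix} with $V_0=\emptyset$ gives $Q_{0t}\ge-2^{34}p^{-1/2}\sum_\psi\E F_\psi^2$. Also $Q_{2t}\ge0$, on fixing $y$ and applying \eqref{TL} with labels in $\{1,2\}$. Thus $Q_{0t}+\lambda Q_{1t}+\lambda^2Q_{2t}\ge0$.

Now let $t=0$, and let $Q'$ be the contribution to $Q_{10}$ of the fold of our reflection. Its graph on $I\times H$ is the one induced from $\nu_{00}$, less $18$ edges. So Lemma \ref{mix} gives $Q_{00}\ge-\lambda Q'$.

For the other four pairings apply Lemma \ref{mix}, with $V_1,V_2$ the rows belonging to the two caps and $V_0$ the remaining row. An unrelated pair can only consist of the two caps. Hence $V_0\cup V_1$ and $V_0\cup V_2$ always carry the graph $\Gamma'$ used in $\nu_{20}$, and the four main terms add up to an average of squares, as in \eqref{TL}. It follows that $Q_{10}\ge Q'-2^{26}p^{-1/2}Q''$, where
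\[ Q''=\E_{a,b\in\F_p^H}\big(F(a,a,b)^2+F(b,a,a)^2\big)D_{\Gamma'}(a,b). \]
Finally $Q_{20}\ge Q''$, by \eqref{TL} with labels in $\{1,2\}$. Thus $Q_{00}+\lambda Q_{10}+\lambda^2Q_{20}\ge0$.
\end{proof}

\subsection{The seminorm}
Let $\Omega=\prod_{p_0<p\le R}\F_p$, and let $W,W'$ be the corresponding product measures on $\Omega^V$. We write $W(F_v)=\int\prod_vF_v(z_v)\,dW$, and similarly for other measures. A tensor product of positive semidefinite forms is positive semidefinite, so $W$ is reflection positive. For real $F$ put $\|F\|=W(F,\dots,F)^{1/36}$. We have the chessboard estimate \cite{FILS}
\begin{equation}\label{holder}
|W(F_v)|\le\prod_v\|F_v\|.
\end{equation}
To see this, suppose that all $\|F_v\|<1$, and place these functions on $V$, with repetition allowed, so as to maximise $|W|$. By Cauchy--Schwarz, overwriting a half by the reflection of the other half preserves maximality. Three such steps in each coordinate make the arrangement constant, so the maximum is less than $1$. Homogeneity gives \eqref{holder}.

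It follows that $\|\cdot\|$ is a translation-invariant seminorm with $\|F\|\ge|\E F|$. Expanding and using \eqref{holder}, we also get
\begin{equation}\label{convex}
\|\tfrac12(F+G)\|^{36}+\|\tfrac12(F-G)\|^{36}\le\max(\|F\|,\|G\|)^{36}.
\end{equation}
For $t$ dividing $|\Omega|$ and $u\in\Z/t\Z$, let $F(u,\cdot)$ be the function obtained by fixing the coordinates at the primes dividing $t$.

\begin{lemma}\label{error}
If $\|F_v(u,\cdot)\|\le1$ for all $v\in V$ and $u\in\Z/t\Z$, then
\[ \Big|\Big(\bigotimes_{p\mid t}(W_p'-W_p)\otimes\bigotimes_{p\nmid t}W_p\Big)(F_v)\Big|\le\prod_{p\mid t}2^{93}p^{-7/6}. \]
\end{lemma}
\begin{proof}
Put $U=\Sq-1$. Then $|U|=1$, and a direct calculation gives
\begin{equation}\label{UU}
\E_{x,x'}|\E_yU(\pm(y-x))U(\pm(y-x'))|\le4/p
\end{equation}
when the signs agree. Apart from a measure of total variation at most $2^{141}p^{-3/2}\le p^{-7/6}$, the measure $W_p'-W_p$ is a sum of $25$ terms from $\nu_{11}$. Each is multiplied by $U(z_{33}-z_{11})$ and by a coefficient at most $2^{87}/p$. Expand the product, and condition on the labels wherever the small measure is chosen. It suffices to gain a factor $(4/p)^{1/6}$ at each of the other primes $p\mid t$.

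At such a prime, the six columns $H\times\{j\}$ are paired by a non-crossing pairing, and each pair carries an independent variable in $\F_p^3$. The factor $U$ involves one coordinate from each of two of these variables. Integrating over the primes $p\nmid t$ gives a reflection positive form in the six columns. By \eqref{holder}, it is bounded by $1$ on every arrangement arising below.

Fix a reflection of the columns, and renumber them so that its halves are $\{1,2,3\}$ and $\{4,5,6\}$. Let $P$ be the set of primes whose pairing is not the fold of this reflection. For $p\in P$, at least one variable $x_p$ in the factor $U$ belongs to a cap. Call the other $y_p$, and write the factor as $U(x_p,y_p)$. Split $P=P_1\cup P_2$ according to the half containing that cap. Fix all other variables and discard the factors $U$ with $p\notin P$. What remains is $\E_y\langle G_{1,y},G_{2,y}\rangle$, where $G_{i,y}$ is the average over $(x_p)_{p\in P_i}$ of $\prod_{P_i}U(x_p,y_p)$ times the functions in half $i$. By Cauchy--Schwarz this is at most $(I_1I_2)^{1/2}$, where $I_i=\E_y\langle G_{i,y},G_{i,y}\rangle$.

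In $I_1$, each $p\in P_1$ contributes $U(x_p,y_p)U(x_p',y_p)$. There are two cases.
\begin{itemize}
\item $x_p$ occupies columns $1,2$ and $x'_p$ occupies $5,6$, while $y_p$ can occur only in $3,4$.
\item $x_p$ occupies columns $2,3$ and $x'_p$ occupies $4,5$, while $y_p$ can occur only in $6,1$.
\end{itemize}
In each case one of $x_p,x_p'$ lies within whichever of the halves $\{2,3,4\}$, $\{5,6,1\}$ is free of $y_p$. Fix the other, bound its factor $U$ by $1$, and apply Cauchy--Schwarz across these halves as before. Each $p\in P_1$ retains two factors $U$ in exactly one of the two resulting expressions, and there $y_p$ occurs nowhere else. So \eqref{UU} gives $I_1\le\prod_{P_1}(4/p)^{1/2}$. The same applies to $I_2$, and we have gained $\prod_P(4/p)^{1/4}$.

Every prime lies in $P$ for at least two of the three reflections. Taking the geometric mean of the three bounds completes the proof.
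\end{proof}

Taking $t=p$ and all $F_v=1$ shows that $W_p'$ has mass $1+O(p^{-7/6})$. Hence $W'$ has mass $\asymp1$.

\begin{lemma}\label{decay}
Let $\nu\in\{W,W'\}$. If all frequencies of one of the $F_v$ have denominator at least $Q$, then $\nu(F_v)\ll Q^{-1/4+\eps}\prod_v\|F_v\|_{70}$.
\end{lemma}
\begin{proof}
Normalise each factor $\nu_p$. Its one-point marginals are uniform. Let $g(z_v)$ have mean zero, and let $G$ depend on the other labels. Then $\int gG\,d\nu_p\ll p^{-1/4}\|g\|_2\|G\|_{L^2(\nu_p)}$. For the term $\nu_{00}$ this follows from Lemma \ref{mix} with $V_1=\{v\}$ and \eqref{weil}. For the other terms it follows from Cauchy--Schwarz, since their mass is $O(p^{-1/2})$.

Thus conditional expectation on the other labels has norm $O(p^{-1/4})$ on functions of mean zero. It also preserves constants and means. Taking tensor products gives norm $\ll Q^{-1/4+\eps}$ on the functions in question, and H\"older's inequality finishes the proof.
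\end{proof}

\section{Liftings and a level inequality}\label{s4}

For a finitely supported $f$ on $\Z$ and a rough squarefree $q\le R$, let $f^{(q)}$ be the function $\sum\wh f(\xi)e(\xi z)$ on $\Omega$, summed over $\xi$ of exact denominator $q$. For a set $\cS$ of such $q$, put $\LL_\cS f=\sum_{q\in\cS}f^{(q)}$. We write $\LL$ when all $q\le R$ are used, and $\LL^t$ when all those coprime to $t$ are used. Define
\[ \Phi(f)=\|\LL f\|\ge\Big|\sum_xf(x)\Big|,\qquad f_{t,u}(x)=t1_{x\equiv u\ (t)}f(x). \]
Call $f$ \emph{tame} if it is supported on $[0,X]$, if $|f|\le X^{-1+\kappa}$, and if $\|f_{t,u}\|_1\le t^{2\theta}$ for all rough squarefree $t\le R$ and all $u$.

\begin{proposition}\label{level}
Let $f$ be tame, let $t$ be rough and squarefree, and let $tQ\le R$. If $\cS\subset[1,Q]$ consists of numbers coprime to $t$, then $\|\LL_\cS f_{t,u}\|_{2m}\ll_mX^\eps(tQ)^{2\theta}$ for every integer $m\ge1$.
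\end{proposition}
\begin{proof}
Put $g=f_{t,u}$ and $F=\LL_\cS g$. We claim that
\begin{equation}\label{moment}
\|F\|_{2m}^2\ll_mQ^\eps\max_{d,r}\sum_{q\in\cS,\ d\mid q}\E\big(g^{(q)}(z)^2\mid z\equiv r\ (d)\big).
\end{equation}
The average of $\prod_{j\le2m}g^{(q_j)}$ vanishes unless $q_j=\prod_{J\ni j}t_J$ for some integers $t_J$, indexed by sets with $|J|\ge2$. Apply Cauchy--Schwarz in each $t_J$, pointwise on $\Omega$, and then the divisor bound. This gives $\E F^{2m}\ll_mQ^\eps\sum_{q_1,\dots,q_m}\E\prod_j(g^{(q_j)})^2$. Now sum over $q_m$, grouping by the $O_m(Q^\eps)$ values of $d=(q_m,q_1\cdots q_{m-1})$ and first averaging over the coordinates dividing $q_m/d$. Repeating this for $q_{m-1},\dots,q_1$ proves \eqref{moment}.

Let $\mathcal M$ be the maximum of $(tQ)^{-2\theta}\|\LL_\cS f_{t,u}\|_2$ over all permitted data. On $z\equiv r\ (d)$ we have $g^{(dq)}=(g\,c_d(r-\cdot))^{(q)}$, where $c_d(x)=\sum_{d'\mid(d,x)}(-1)^{\omega(d/d')}d'$ is Ramanujan's sum. So \eqref{moment} gives
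\begin{equation}\label{Mbound}
\|F\|_{2m}\ll_mX^\eps\mathcal M(tQ)^{2\theta}.
\end{equation}
It remains to show that $\mathcal M\ll X^\eps$. Take data attaining $\mathcal M$. If $Q\le X^\eps$, we use $\|F\|_2\le Q\|g\|_1$.

Otherwise let $m$ be maximal with $Q^{4m}\le X/t$. Then $5\le m\le1/\eps$, and $X^{\kappa/2m}\le Q^{2.6\kappa}\le Q^{2\theta}$. The frequencies of $F^{2m}$ have denominators at most $Q^{2m}$ and coprime to $t$. The absolute values of its Fourier coefficients sum to at most $(Q\|F\|_2)^{2m}$. Summing geometric series, we see that the sum of $F(x)^{2m}$ over $0\le x\le X$ with $x\equiv u\ (t)$ is $\ll(X/t)\|F\|_{2m}^{2m}$. By H\"older's inequality,
\[ \mathcal M^2(tQ)^{4\theta}=\|F\|_2^2=\sum_xg(x)F(x)\ll t^{2\theta}X^{\kappa/2m}\|F\|_{2m}. \]
Together with \eqref{Mbound}, this gives $\mathcal M\ll X^\eps$.
\end{proof}

\begin{corollary}\label{lift}
Let $\nu\in\{W,W'\}$, let $f$ and the $f_v$ be tame, and let $t$ divide $|\Omega|$.
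\begin{enumerate}
\item If some $\cS_v\subset[Q,\infty)$, where $Q\ge1$, then $\nu(\LL_{\cS_v}f_v)\ll X^\eps Q^{-1/6}$. In particular $\Phi(f)\ll X^\eps$.
\item For $u\in\Z/t\Z$ we have $\|\LL f(u,\cdot)\|\ll X^\eps3^{\omega(t)}t^{2\theta}$.
\item Replacing each $\LL f_v(u_v,\cdot)$ by $\LL^t(f_v)_{t,u_v}$ changes the value of $\nu$ on these functions by $O(t^{O(1)}X^{-1/150})$. This also holds if some of the arguments are instead the constant $1$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), split each $\cS_v$ into dyadic ranges. By Lemma \ref{decay} and Proposition \ref{level}, a term whose largest range has size $Q'$ is $\ll X^\eps Q'^{-1/4+72\theta}$, and $72\theta=1/12$. For the other parts, use
\[ \LL f(u,\cdot)=\sum_{d\mid t}\ \sum_{q\le R/d,\ (q,t)=1}\big(f\,c_d(u-\cdot)\big)^{(q)}. \]
Expanding $c_d$ gives at most $3^{\omega(t)}$ functions to which Proposition \ref{level} applies, and the same argument proves (2). Extending each inner sum to $q\le R$ gives $\LL^tf_{t,u}$. The added terms have $q>R/t$, and $t^{-1}f\,c_d(u-\cdot)$ is tame. So (3) follows from (1).
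\end{proof}

We may therefore fix $Z=X^{o(1)}$, with $Z\ge e^{\sqrt{\log X}}$, such that $\Phi(f)\le Z$ for every tame $f$.

\section{Exponential sums}\label{s5}

Call a residue $h_0$ modulo an even number $m$ \emph{admissible} if every $h\equiv h_0\ (m)$ is a nonzero square in $\Z_p$ for every $p\mid m$. For $\xi$ of denominator $q$, let $G(\xi)$ be the average of $e(\xi n^2)$ over the units $n$ modulo $q$. For odd $q$, it vanishes unless $q$ is squarefree.

\begin{proposition}\label{circle}
Let $h_0$ be admissible modulo $m\le X^{1/1000}$, and let $f,g$ be supported on $[0,X]$. Suppose that $y-x$ is a positive non-square congruent to $h_0$ whenever $f(x)g(y)\ne0$. Then, summing over $\xi$ with denominator at most $R$ and coprime to $m$,
\[ \sum_\xi G(\xi)\overline{\wh f(\xi)}\wh g(\xi)\ll X^{1-1/50}\|f\|_2\|g\|_2. \]
\end{proposition}
\begin{proof}
Let $r$ be the number of square roots of $h_0$ modulo $m$. We define two functions supported on the $h\in[1,X]$ with $h\equiv h_0\ (m)$. The first is $a(h)=\sum_\xi G(\xi)e(-\xi h)$. The second vanishes off the squares, and for $n\ge1$ is given by
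\[ b(n^2)=\frac{2n}rw(n),\qquad w(n)=\sum_{\substack{d\le R\text{ squarefree}\\(d,m)=1}}\frac{(-1)^{\omega(d)}}{\varphi(d)}c_d(n). \]
The sum to be estimated equals $\sum_{x,y}f(x)g(y)(a-b)(y-x)$. By Parseval, it suffices to show that $\sum_h(a-b)(h)e(\beta h)\ll X^{1-1/50}$ for all $\beta$.

Including the congruence conditions, both $a$ and $w/r$ are combinations of additive characters of denominator at most $mR$. The absolute values of the coefficients sum to at most $R^2$ and $R$ respectively. Put $P=X^{1/5}$, and write $\beta=\zeta+\beta'$, where $\zeta$ has denominator $q\le X/P$ and $|\beta'|\le P/qX$.

Suppose that $q>P$. Then $\beta$ is at distance $\gg P/XmR$ from every fraction of denominator at most $mR$, so $a$ contributes $\ll XmR^3/P$. Weyl's inequality \cite[Chapter 8]{IK} bounds sums of $e(\beta n^2+\alpha n)$ over subintervals of $[1,X^{1/2}]$ by $O((X/P)^{1/2}\log X)$, uniformly in $\alpha$. So $b$ contributes $\ll XRP^{-1/2}\log X$. Both bounds are acceptable.

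Suppose that $q\le P$. Write $\zeta=\zeta_1+\zeta_2$, where the denominator of $\zeta_1$ divides a power of $m$ and the denominator $q_2$ of $\zeta_2$ is coprime to $m$. For $p\mid m$, squaring maps the preimage of $h_0+m\Z_p$ onto that set, two-to-one and with derivative of constant absolute value. It therefore preserves normalised Haar measure. By partial summation, our sum is
\[ \frac1m\E_{h\equiv h_0\,(m)}e(\zeta_1h)\Big(1_{q_2\le R}G(\zeta_2)-\E_nw(n)e(\zeta_2n^2)\Big)\int_0^Xe(\beta'h)\,dh+O(mR^2PX^{1/2}). \]
Only the terms of $w$ with $d\mid q_2$ contribute. If $q_2\le R$, they sum to $1_{(n,q_2)=1}q_2/\varphi(q_2)$, and the bracket vanishes. If $q_2>R$, each term factors over the $p^k\,\|\,q_2$. By Gauss sums, the factor is at most $p^{-k/2}$ when $p\nmid d$, and at most $2p^{-k/2}$ when $p\mid d$. So the bracket is at most $3^{\omega(q_2)}q_2^{-1/2}\ll X^{-1/50}$.
\end{proof}

\section{Separation and localisation}\label{s6}

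Suppose from now on that Theorem \ref{main} is false. Then there are arbitrarily large $X$ such that $s(X)/X^{1-c}\ge s(X')/X'^{1-c}$ for all $X'\le X$. We let $X\to\infty$ through these values. Terms $o(1)$ may depend on fixed constants, but are uniform in everything else. Let $A\subset[0,X)$ be a set of size $s(X)\ge X^{1-c}$ with no nonzero square difference, and put $\mu=1_A/|A|$.

Let $T$ be the set of all places. We map $x\in[0,X)$ to $Y_T$ using the binary digits of $x/X$ and the base $b_p$ digits of $x$, the latter read from the least significant end. Cells thereby become sets of integers. If two cells are adjacent, the differences from the first to the second are positive and lie in one admissible residue modulo $\prod_pb_p^{j_p}$.

A \emph{class} $\sigma$ is a residue class $r\ (q^2)$ with $q=q_\sigma$ rough and $0\le r<q^2$. We put $\vol(\sigma)=q^{-2}$ and $f[\sigma](x)=f(r+q^2x)$. A \emph{box} is the intersection of a cell and a class, and its volume is the product of theirs. A box is a progression with square common difference, so our choice of $X$ gives
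\begin{equation}\label{frost}
\mu(Q)\le2\vol(Q)^{1-c}\qquad\text{for every box $Q$ of volume at least }1/X.
\end{equation}
In particular $\mu[\sigma]/2\vol(\sigma)^{1-c}$ is tame if $\vol(\sigma)\ge X^{-\delta_0-o(1)}$, because $c+\delta_0<\kappa$.

Call $f$ \emph{moderate} if $|f|\le X^{o(1)}\mu[\sigma]$ for a class of volume $X^{-o(1)}$. Such a function is $X^{o(1)}$ times a tame one. Define
\[ \Phi^*(f)=\max\big\{\vol(\sigma)^{\theta-1}\Phi((\phi f)[\sigma]):\ |\phi|\le1,\ \vol(\sigma)\ge X^{-\delta_0}\big\}. \]
For moderate $f$, the quantity being maximised is at most $X^{o(1)}\vol(\sigma)^{\theta-c}$. So if $\Phi^*(f)\ge X^{-o(1)}$, the maximum is attained with $\vol(\sigma)=X^{-o(1)}$. Applying this remark again to the resulting $g=(\phi f)[\sigma]$ shows that $\Phi^*(g)=\Phi(g)\ge X^{-o(1)}$. We call a moderate function with this last property \emph{stable}.

Suppose that every prime dividing $q_\sigma$ divides $t$. The seminorm is invariant under $z\mapsto a^2z+b$, and $\LL^tf$ is an average of translates of $\LL f$. Hence
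\begin{equation}\label{rescale}
\|\LL^t(f1_\sigma)\|=\|\LL^tf[\sigma]\|\le\Phi(f[\sigma]).
\end{equation}
Splitting a residue modulo $t$ into $t$ classes, we deduce that
\begin{equation}\label{fibre}
\|\LL^t(\phi f)_{t,u}\|\le t^{2\theta}\Phi^*(f)\qquad(|\phi|\le1,\ t^2\le X^{\delta_0}).
\end{equation}

\begin{lemma}[Separation]\label{sep}
There is an absolute constant $c_0>0$ with the following property. Let $f_1,f_2$ be supported in a pair of adjacent cells, with $|f_i|\le X^{o(1)}\mu$. Suppose that these cells and the class $\sigma$ have volume $X^{-o(1)}$, and put $f=f_1[\sigma]$ and $g=f_2[\sigma]$. If $\Phi^*(f),\Phi^*(g)\le B$, where $B\ge X^{-o(1)}$, then $\Phi(f+g)\le2(1-c_0)B$.
\end{lemma}
\begin{proof}
Put $F_{11}=\LL f$, $F_{33}=\LL g$, and $F_v=\frac12\LL(f+g)$ for the other $v$. If the conclusion fails and $c_0$ is small, then \eqref{convex} and \eqref{holder} give $W(F_v)\ge\frac12B^{36}$.

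Let $\delta$ be a small absolute constant. Expand $W'-W$ as the sum over $t>1$ of the measures in Lemma \ref{error}. By Corollary \ref{lift}(2), the terms with $t>X^\delta$ contribute at most $X^{-\delta/13+o(1)}$. For $t\le X^\delta$, Corollary \ref{lift}(3) and \eqref{fibre} give $\|F_v(u,\cdot)\|\le(1+o(1))t^{2\theta}B$. Since
\[ \sum_{p>p_0}2^{93}p^{-7/6+72\theta}\le12\cdot2^{93}p_0^{-1/12}<\tfrac1{10}, \]
it follows that $W'(F_v)\ge\frac14B^{36}$.

Now restrict the $34$ functions other than $F_{11},F_{33}$ to denominators at most $X^\delta$. By Corollary \ref{lift}(1), this changes $W'(F_v)$ by at most $X^{-\delta/6+o(1)}$. Expanding these functions into characters gives $X^{O(\delta)}$ terms, with coefficients at most $X^{o(1)}$. In one such term, let $t\le X^{34\delta}$ be the common denominator of the characters, and condition on all labels modulo $t$. The labels $u,u'$ at $(1,1),(3,3)$ then differ by the square of a unit. At every other prime, invariance shows that $(z_{11},z_{33})$ is uniform among the pairs with nonzero square difference.

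By Corollary \ref{lift}(3), up to an error $X^{O(\delta)-1/150}$ we are left with a bounded multiple of the sum in Proposition \ref{circle}, for $f_{t,u}$ and $g_{t,u'}$ and with $m=t\prod_pb_p^{j_p}$. The hypotheses hold, since dividing differences by $q_\sigma^2$ preserves them. So this sum is at most $X^{O(\delta)+\kappa-1/50}$. For small $\delta$ we obtain $W'(F_v)\ll X^{-\delta/7}$, a contradiction.
\end{proof}

For a function supported on a class, $\Phi(g)$ can exceed $\Phi(g[\sigma])$ by a power of $q_\sigma$. The next lemma shows that, when a stable function is decomposed, the loss is only a constant per prime.

\begin{lemma}[Localisation]\label{local}
Let $g$ be stable, and write $g=\sum_jg_j$ as a sum of $X^{o(1)}$ moderate functions, with $g_j$ supported on a class $\sigma_j$ of volume $X^{-o(1)}$. Then, for an absolute constant $C_1\ge1$,
\[ \Phi(g)\le(1+o(1))\sum_jC_1^{\omega(q_{\sigma_j})}\Phi(g_j[\sigma_j]). \]
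\end{lemma}
\begin{proof}
We have $\Phi(g)^{36}=\sum_jW(\LL g_j,\LL g,\dots,\LL g)$. Fix $j$, and let $t$ be the product of the primes dividing $q_{\sigma_j}$. By Corollary \ref{lift}(3), up to an error $O(X^{-1/200})$ the $j$th term is
\begin{equation}\label{cond}
\E\,W\big(\LL^tg_j,\ \LL^tg_{t,u_2},\dots,\LL^tg_{t,u_{36}}\big).
\end{equation}
Here $(u_v)$ has the law $\bigotimes_{p\mid t}W_p$, conditioned on $u_1$ being the residue of $\sigma_j$.

We claim that the conditional density at $p$ is a linear combination, with coefficients of total size $O(1)$, of tensors of two kinds:
\begin{itemize}
\item[(a)] $\bigotimes_{v\ge2}\phi_v$, with all $|\phi_v|\le1$;
\item[(b)] $p^{-1/2}\E\bigotimes_{v\ge2}\phi_v$, where each $\phi_v$ is either $p1_a$ for some $a\in\F_p$, or a centred Gaussian vector with covariance matrix at most $p\,\mathrm{Id}$. The Gaussians may be correlated.
\end{itemize}
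The terms other than $\nu_{00}$ have conditional mass $O(p^{-1/2})$, so they are covered by (b). In $\nu_{00}$, replace the factors not involving $u_1$ by $1$, one at a time. What remains at the end is a bounded multiple of a tensor of kind (a). In each difference, fixing all but two labels leaves a kernel of operator norm $O(p^{-1/2})$. A kernel of norm at most $1$ has a singular value decomposition $\sum s_ie_i\otimes e_i'$ with $s_i\le1$. It therefore equals $\E\,\phi\otimes\phi'$, where $\phi=\sum\gamma_i\sqrt{s_i}e_i$ and $\phi'=\sum\gamma_i\sqrt{s_i}e'_i$ with independent standard Gaussians $\gamma_i$. This proves the claim.

Choose one of these tensors for each $p\mid t$, and let $t'$ be the product of the primes of kind (b). The $v$th argument in \eqref{cond} becomes $\LL^t(\phi_vg)$, where $\phi_v$ is now a product of independent factors over $p\mid t$. By convexity, $\E\|\LL^t(\phi_vg)\|^{36}$ can only increase if each covariance is raised to $p\,\mathrm{Id}$. Wick's formula then expresses it as a sum of $O(1)^{\omega(t)}$ averages of values of $W$ on functions $\LL^t(\phi g)_{t',a}$ with $|\phi|\le1$. By \eqref{holder} and \eqref{fibre}, it is at most $O(1)^{\omega(t)}t'^{72\theta}\Phi(g)^{36}$.

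By \eqref{holder}, H\"older's inequality and \eqref{rescale}, our choice contributes at most
\[ O(1)^{\omega(t)}t'^{-1/2+70\theta}\,\Phi(g_j[\sigma_j])\,\Phi(g)^{35} \]
to \eqref{cond}. Since $70\theta<1/2$, the lemma follows.
\end{proof}

\section{Completing the argument}\label{s7}

Put $\gamma=\frac1{520}$, $\gamma'=\frac1{515}$ and $(\theta_1,\theta_2,\theta_3)=(\frac1{876},\frac1{873},\frac1{870})$. Thus $\theta_1<\theta_2<\theta_3<\theta$, and
\begin{equation}\label{harmonic}
1/\gamma+1/\theta_1<1/c.
\end{equation}
Let $M$ be given by Proposition \ref{small} with exponent $\gamma'$ and $\Lambda=4e^{10}$. Let $K$ be large in terms of $M$ and $c_0$. Then let $p_1$ and $C_2$ be large in terms of all the preceding constants, and put $h=\lceil C_2\log Z\rceil$.

Call an integer \emph{huge} if all its prime factors exceed $p_1$; this includes $1$. A huge $d$ has at most $d^{1/\log_2p_1}$ divisors. The \emph{index} of a class $\tau$ in a class $\sigma\supset\tau$ is $q_\tau/q_\sigma$.

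\subsection{Atoms}
We first carry out in advance all density increments at the primes up to $p_1$.

\begin{lemma}\label{atoms}
There are a cell $C_0$ and a class $\sigma_0$, and $X^{o(1)}$ functions $\mu_\ell\ge0$ with weights $\pi_\ell\ge0$, having the following properties. Here $v(C)=\vol(C)/\vol(C_0)$ and $v(\sigma)=\vol(\sigma)/\vol(\sigma_0)$.
\begin{enumerate}
\item We have $\mu_\ell\le X^{o(1)}\mu$, and $\mu_\ell$ is supported on a box $y_\ell\cap\rho_\ell$ of volume $X^{-o(1)}$. The cell $y_\ell\subset C_0$ has relative shape $(h,\dots,h)$, and the class $\rho_\ell\subset\sigma_0$ has huge index.
\item If $\vol(\sigma)\ge X^{-1/3}$, then $\mu_\ell(\sigma)\le n_\ell(\sigma):=(\vol(\sigma\cap\rho_\ell)/\vol(\rho_\ell))^{1-\theta_1}$.
\item For $C\subset C_0$ and $\sigma\subset\sigma_0$, the sum of the $\pi_\ell$ with $y_\ell\subset C$ and $\rho_\ell\subset\sigma$ is at most $v(C)^{1-\gamma}v(\sigma)$.
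\item $\sum_\ell\pi_\ell\|\mu_\ell\|_1\ge1/2Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{system} on a box $Q=C_0\cap\sigma_0$ is a family of disjoint nonempty sets $B_\ell\subset A\cap Q_\ell$. Here the $Q_\ell=y_\ell\cap\rho_\ell$ are boxes of volume at least $1/X$, with shape and index as in (1). Put $s=\gamma/\theta_1$. The \emph{value} of the system is
\[ \vol(Q)^{\gamma-1}\sum_\ell\mu(B_\ell)a_\ell^s,\qquad\text{where }a_\ell=\frac{\mu(B_\ell)}{\vol(Q_\ell)}v(\rho_\ell)^{\theta_1}. \]
Choose $Q$ and a system of maximum value. Let $\pi$ be the probability distribution proportional to $\mu(B_\ell)a_\ell^s$.

Partitioning $A$ by cells of shape $(h,\dots,h)$ gives value at least $1$, by Jensen's inequality. By \eqref{frost}, $a_\ell\le X^{o(1)}\vol(Q)^{-c}v(\rho_\ell)^{\theta_1-c}$, so the value is at most $X^{o(1)}\vol(Q)^{\gamma-c(1+s)}$. This exponent is positive by \eqref{harmonic}. Hence $\vol(Q)=X^{-o(1)}$.

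By \eqref{frost}, the $\ell$ with $a_\ell^s<1/8$ have total weight at most $1/4$, and we discard them. For the others, the bound on $a_\ell$ shows that $\vol(Q_\ell)$, and hence $\mu(B_\ell)$, is $X^{-o(1)}$. In particular there are only $X^{o(1)}$ of them.

To prove (3), take the sets $B_\ell$ in question and subdivide them by the cells of relative shape $(h,\dots,h)$ in $C$. This gives a system on $C\cap\sigma$. By convexity, subdivision does not decrease $\sum\mu(B_\ell)a_\ell^s$. The change of class multiplies each $a_\ell^s$ by $v(\sigma)^{-\gamma}$. Comparison with the maximum value gives (3).

Next we remove pieces from each $B_\ell$. Suppose that a class $\tau\subset\rho_\ell$ of volume at least $X^{-1/2}$ meets what remains of $B_\ell$ in a set $B'$ with
\[ \mu(B')>Z(\vol(\tau)/\vol(\rho_\ell))^{1-\theta_1}\mu(B_\ell). \]
Then remove $B'$, and repeat for as long as possible. Consider the pieces for which the index of $\tau$ in $\sigma_0$ has a given $p_1$-smooth part $m$. They form systems on the $m^2$ boxes $C_0\cap\sigma$ with $\sigma$ of index $m$ in $\sigma_0$. In these systems, the quantity $a$ attached to a piece of $B_\ell$ is at least $Zm^{2\theta_1}a_\ell$. Comparing their values with the maximum gives $\sum\pi_\ell\mu(B')/\mu(B_\ell)\le Z^{-s}$.

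There are only $(\log X)^{O(1)}$ values of $m$, so the sum over all pieces is $o(1)$. Let $\mu_\ell$ be the restriction of $\mu$ to what remains of $B_\ell$, divided by $Z\mu(B_\ell)$. Then (1), (2) and (4) hold.
\end{proof}

\subsection{States}
A \emph{state} $(C,\sigma,w,f)$ consists of a cell $C\subset C_0$, a class $\sigma\subset\sigma_0$, weights $0\le w_\ell\le\pi_\ell$ which vanish unless $y_\ell\subset C$, and a function with $|f|\le\sum w_\ell\mu_\ell$. Its \emph{mass} is $N=N_w(\sigma)=\sum w_\ell n_\ell(\sigma)$, and its \emph{energy} is $E=\Phi(f[\sigma])/N$.

For a class $\tau\subset\sigma$, let $N_w(\sigma;\tau)$ be the part of this sum with $\rho_\ell\cap\sigma\subset\tau$. The state is \emph{regular} if, for all such $\tau$,
\[ N_w(\sigma;\tau)\le(\vol(\tau)/\vol(\sigma))^{1-\theta_3}N_w(\sigma). \]

Let $\sigma'\subset\sigma$ have index $d$. For $e\mid d$, let $\sigma_e\supset\sigma'$ be the class of index $e$ in $\sigma$. If $\rho_\ell$ meets $\sigma'$, then the smallest class containing $\sigma'$ and $\rho_\ell\cap\sigma$ is some $\sigma_e$ with $e$ huge, and $n_\ell(\sigma')=(d/e)^{-2+2\theta_1}n_\ell(\sigma)$. Therefore
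\begin{equation}\label{divisors}
N_w(\sigma')\le\sum_{e\mid d,\ e\text{ huge}}(d/e)^{-2+2\theta_1}N_w(\sigma;\sigma_e).
\end{equation}
Applying this inside $\sigma_0$ and using Lemma \ref{atoms}(3), we find that every state satisfies
\begin{equation}\label{massbound}
N\le v(C)^{1-\gamma}v(\sigma)^{1-(\theta_1+\theta_2)/2}.
\end{equation}

Suppose now that the state is regular. Let $w'\le w$ have $N_{w'}(\sigma)=\beta N$, with $\beta\gg_M1$, and let $d'$ be the largest huge divisor of $d$. By \eqref{divisors},
\[ N_{w'}(\sigma')\le d^{-2+2\theta_1}\beta N\Big(1+\beta^{-1}\sum_{1<e\mid d'}e^{2(\theta_3-\theta_1)}\Big). \]
As $p_1$ is large, the bracket is at most $d'^{2(\theta-\theta_1)}$. Hence
\begin{equation}\label{spread}
N_{w'}(\sigma')\le(\vol(\sigma')/\vol(\sigma))^{1-\theta}\beta N.
\end{equation}
Take $w'=w$ and use Lemma \ref{atoms}(1) and (2). For a regular state with $\vol(\sigma)\ge X^{-1/10}$, we see that $f[\sigma]/\max(N,X^{-\delta_0})$ is tame. Thus
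\begin{equation}\label{energy}
\Phi(f[\sigma])\le Z\max(N,X^{-\delta_0}).
\end{equation}

Let $\Psi$ be the maximum of
\[ E^KN\,v(C)^{\gamma'-1}v(\sigma)^{\theta_2-1} \]
over the regular states with $N\ge X^{-\delta_0}$, or $0$ if there are none. By \eqref{massbound}, only finitely many $C,\sigma$ occur, and \eqref{energy} applies to all these states.

\begin{lemma}\label{decomp}
Let $(C,\sigma,w,f)$ be any state with $\vol(\sigma)=X^{-o(1)}$. Then $f1_\sigma$ is a sum of $X^{o(1)}$ functions $f_j$ with $|f_j|\le|f|$, supported on classes $\tau_j\subset\sigma$ of index $d_j=X^{o(1)}$, such that
\[ \sum_jC_1^{\omega(d_j)}\Phi(f_j[\tau_j])\le\frac K{K-1}N^{1-1/K}\big(\Psi v(C)^{1-\gamma'}v(\sigma)^{1-\theta_2}\big)^{1/K}+X^{-\delta_0/2}. \]
\end{lemma}
\begin{proof}
Choose a class $\tau_1\subset\sigma$, of index $d_1$ say, which is minimal subject to $N_w(\sigma;\tau_1)\ge d_1^{-2+2\theta_3}N_w(\sigma)$. The class $\sigma$ itself satisfies this inequality. The index $d_1$ divides that of some $\rho_\ell$ in $\sigma_0$, so it is huge and $X^{o(1)}$. Remove the atoms with $\rho_\ell\cap\sigma\subset\tau_1$, and repeat with the remaining atoms until no mass is left.

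Split $f1_\sigma$ in proportion to $\sum w_\ell\mu_\ell$ over each group. In the $j$th group we have $n_\ell(\tau_j)=n_\ell(\sigma)$. By minimality, this group gives a regular state on $\tau_j$. Its mass $N_j$ satisfies $N_j\ge d_j^{-2+2\theta_3}N_{\ge j}$, where $N_{\ge j}=\sum_{i\ge j}N_i$. By the definition of $\Psi$, or by \eqref{energy} if $N_j<X^{-\delta_0}$,
\[ \Phi(f_j[\tau_j])\le N_jN_{\ge j}^{-1/K}d_j^{-2(\theta_3-\theta_2)/K}\big(\Psi v(C)^{1-\gamma'}v(\sigma)^{1-\theta_2}\big)^{1/K}+ZX^{-\delta_0}. \]
Since $d_j$ is huge, $C_1^{\omega(d_j)}\le d_j^{2(\theta_3-\theta_2)/K}$. Finally, $\sum_jN_jN_{\ge j}^{-1/K}\le\int_0^Nx^{-1/K}\,dx$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Apply Lemma \ref{decomp} to $(C_0,\sigma_0,\pi,\sum\pi_\ell\mu_\ell)$. The seminorm of a function is at least its sum, so Lemma \ref{atoms}(4) gives $\Psi\ge(5Z)^{-K}$.

Fix a regular state $(C,\sigma,w,f)$ attaining $\Psi$, with mass $N$ and energy $E$. By \eqref{massbound} and \eqref{energy},
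\[ (5Z)^{-K}\le\Psi\le E^Kv(C)^{\gamma'-\gamma}v(\sigma)^{(\theta_2-\theta_1)/2},\qquad E\le Z. \]
Hence $E$, $v(C)$ and $v(\sigma)$, and therefore also $N$, are at least $Z^{-O(K)}$. Since $C_2$ is large, every $y_\ell\subset C$ prescribes at least $M$ further digits at each place.

Consider a state $(C',\sigma,w',f')$ with $C'\subset C$, $w'\le w$, and mass $\beta N$, where $\beta\gg_M1$. Put $u=\vol(C')/\vol(C)$. We claim that
\begin{equation}\label{key}
\Phi^*(f'[\sigma])\le(1+2/K)\,\beta\,(u^{1-\gamma'}/\beta)^{1/K}\,\Phi(f[\sigma]).
\end{equation}
We may assume that the left side is at least $X^{-o(1)}$. It then equals $x^{\theta-1}\Phi(g)$ for a stable function $g=(\phi f')[\sigma']$, where $\sigma'\subset\sigma$ has relative volume $x=X^{-o(1)}$. By \eqref{spread}, the state $(C',\sigma',w',\phi f')$ has mass at most $x^{1-\theta}\beta N$. Apply Lemma \ref{decomp} to this state, followed by Lemma \ref{local}. This gives
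\[ \Phi(g)\le(1+2/K)(x^{1-\theta}\beta N)^{1-1/K}\big(E^KNu^{1-\gamma'}x^{1-\theta_2}\big)^{1/K}. \]
Since $\theta_2<\theta$ and $EN=\Phi(f[\sigma])$, the claim follows.

Finally, spread the mass $w_\ell n_\ell(\sigma)/N$ uniformly over $y_\ell$ for each $\ell$. This gives a probability measure on $C\cong Y_T$. While at least half of it remains, apply Proposition \ref{small} to the normalised remainder, and remove mass as follows.
\begin{itemize}
\item If we obtain a single cell, of relative volume $u$, remove mass $\frac14\Lambda u^{1-\gamma'}$ from it.
\item If we obtain two adjacent cells, remove mass $1/2M$ from each.
\end{itemize}
In each case we do this by reducing the weights of the atoms in those cells. Each step removes mass $\gg_M1$ and at most $\frac14$. So the process stops, leaving mass $\beta_0\in[\frac14,\frac12)$. We split $f$ in proportion to the weights removed and remaining.

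We bound the seminorms of the pieces in units of $(1+2/K)\Phi(f[\sigma])$. By \eqref{key}, the remainder contributes at most $4^{1/K}\beta_0$, and a single cell of mass $\beta$ contributes at most $e^{-10/K}\beta$. By \eqref{key} and Lemma \ref{sep}, a pair of cells of total mass $\beta$ contributes at most $(1-c_0)(2M)^{1/K}\beta$. This is also at most $e^{-10/K}\beta$, since $K$ is large. The triangle inequality now gives
\[ 1\le\Big(1+\frac2K\Big)\cdot\frac{4^{1/K}+e^{-10/K}}2=1-\frac{3-\log2}K+O(K^{-2}). \]
This is false for large $K$, and Theorem \ref{main} follows. \qed

\section{Limitations of the method}\label{s8}

The exponent comes from \eqref{harmonic}, with $1/\gamma>513$ from the small primes and $1/\theta_1>864$ from the large ones. Any improvement to Proposition \ref{small} improves the theorem directly. However, convergence of the sum over primes in Lemma \ref{sep} requires $72\theta<1/6$. So the estimates of Section \ref{s3} cannot give a saving beyond $1/432$, whatever is known about the small primes. Approaching the lower bound $X^{0.7527}$ would need a different treatment of the large primes.

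\end{document}
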